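\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The Bang and Kadets inequalities in any norm]{The Bang and Kadets inequalities in any norm, up to a subpolynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

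\begin{abstract}
Suppose that convex sets $C_1,\ldots,C_N$ cover a convex body $K\subset\R^n$. We prove that homothets of $K$ can be inscribed in the $C_i$ with ratios adding up to at least $\exp(-O(\sqrt{\log n\log\log n}))$. In particular, Bang's affine plank conjecture holds up to a factor $n^{o(1)}$, where the best previous factor was $(1+\sqrt n)/2$.

In Euclidean space we strengthen Balitskiy's multi-plank theorem, and deduce that the least inradius of a $k$-dimensional projection is subadditive, with no loss, for every $k$. His conjectured inequality for arbitrary norms turns out to be false as stated, but true up to a factor $n^{o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^n$ be a convex body, that is, a compact convex set with non-empty interior. The \emph{relative inradius} $r_K(C)$ of a convex set $C$ is the supremum of those $r\ge0$ for which $C$ contains a translate of $rK$. If $C$ is a \emph{plank} (a closed slab bounded by two parallel hyperplanes), then $r_K(C)$ is also called its \emph{relative width}. In two classical situations this quantity is known to be subadditive.

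\begin{theorem}[K.~Ball~\cite{ball}]
If a centrally symmetric convex body $K$ is covered by planks $C_1,\ldots,C_N$, then $\sum_i r_K(C_i)\ge1$.
\end{theorem}

\begin{theorem}[V.~Kadets~\cite{kadets}]\label{thm:kadets}
If an ellipsoid $K$ is covered by convex sets $C_1,\ldots,C_N$, then $\sum_i r_K(C_i)\ge1$.
\end{theorem}

Bang's affine plank conjecture~\cite{bang} says that the first theorem needs no symmetry. Kadets asked about the second one in Banach spaces (see \cite[Problem~7.2]{bezdek}), and Ambrus~\cite{ambrus} conjectured it for all $K$. It is known for certain partitions~\cite{ak}.\footnote{The preprint~\cite{lawrence} announces the general statement, but the proof of its Lemma~4 has a gap: a minimizer is chosen in response to a variable $Y$, and then $Y$ is chosen anew in response to that minimizer. The later papers~\cite{ap,by} regard Bang's conjecture as open.}

For planks and arbitrary $K$, the best lower bound on the sum has been $2/(1+\sqrt n)$, due to Bakaev and Yehudayoff~\cite{by}. For arbitrary convex sets, the best bounds we are aware of come from Theorem~\ref{thm:kadets} and John's theorem: $1/n$ in general, and $1/\sqrt n$ for symmetric $K$. Our main theorem replaces all of these by $n^{-o(1)}$.

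\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ with the following property. If $n\ge3$ and a convex body $K\subset\R^n$ is covered by convex sets $C_1,\ldots,C_N$, then
\[
\sum_{i=1}^N r_K(C_i)\ge\gamma_n:=\exp\left(-c_0\sqrt{\log n\,\log\log n}\right).
\]
\end{theorem}

The gain is asymptotic in $n$, and we do not reach the conjectured constant $1$. We do obtain the constant $1$ for a family of Euclidean radii studied by Balitskiy~\cite{bal}.

\begin{definition}
Let $B$ be a convex body with the origin in its interior, and let $1\le k\le n$. The \emph{upper} and \emph{lower intrinsic inradii} of a convex set $C$ are
\[
r^{(k)}_B(C)=\inf_{\dim L=k}r_B(C+L^\bot),\qquad r^B_{(k)}(C)=\inf_{\dim L=k}r_{B\cap L}(C),
\]
where $L$ is a linear subspace. We omit $B$ when it is the Euclidean unit ball. Thus $r^{(k)}(C)$ is the infimum of the inradii of the $k$-dimensional orthogonal projections of $C$.
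\end{definition}

The multi-plank theorem of~\cite{bal} gives $\sum_i r^{(k)}(C_i)\ge r_{(k)}(K)$. For $k=1$ this is Bang's plank theorem, and for $k=n$ it is Kadets's. In between, $r_{(k)}(K)$ can be strictly smaller than $r^{(k)}(K)$. We show that the larger radius may be used on both sides.

\begin{theorem}\label{thm:euclid}
If a convex body $K\subset\R^n$ is covered by convex sets $C_1,\ldots,C_N$, then
\[
\sum_{i=1}^N r^{(k)}(C_i)\ge r^{(k)}(K)\qquad\text{for all }1\le k\le n.
\]
\end{theorem}

The trivial covering shows that this is sharp for every $K$ and $k$.

Section~\ref{sec:multi} strengthens the multi-plank theorem and proves Theorem~\ref{thm:euclid}. Section~\ref{sec:walk} contains our main tool, a random walk that escapes a family of planks while staying subgaussian. Section~\ref{sec:wide} shows that a convex set either lies in a thin plank or is avoided by a random shift. These results are combined in Section~\ref{sec:main} to prove Theorem~\ref{thm:main}. Section~\ref{sec:normed} treats the conjecture of~\cite{bal} on intrinsic inradii in normed spaces.

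We write $h_C$ for the support function of $C$ and $\pi_F$ for the orthogonal projection onto a subspace $F$. For matrices, $\preceq$ is the positive semidefinite order, and $\|\cdot\|$, $\|\cdot\|_\HS$ are the operator and Hilbert--Schmidt norms. A set \emph{fits in} another if it can be translated into it.

\section{Multi-planks}\label{sec:multi}

\begin{definition}[\cite{bal}]
Let $V\subset\R^n$ be a finite set of at least two points whose smallest enclosing ball is centered at the origin and has radius $r(V)$. A \emph{multi-plank} generated by $V$ is a translate of
\[
\left\{x ~\middle|~ \forall v\in V~\exists v'\in V:\ |x|<|x-v+v'|\right\}
\]
or of its closure. Its \emph{rank} is the dimension of the affine hull of $V$.
\end{definition}

We need two duality lemmas. The first is standard. The second is a variant of the relation between core radii and projections found by Brandenberg and K\"onig~\cite{bk}.

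\begin{lemma}\label{lem:dual}
Let $K\subset\R^n$ be a convex body, let $C$ be non-empty, compact and convex, and let $r>r_K(C)$. Then there are non-zero vectors $a_1,\ldots,a_m$, $2\le m\le n+1$, with
\[
\sum_j a_j=0,\qquad \sum_j h_C(a_j)<r\sum_j h_K(a_j),
\]
and with no other linear relation among them, up to a factor.
\end{lemma}

\begin{proof}
The inequalities $\ip ax\le h_C(a)-rh_K(a)$, $a\ne0$, have no common solution $x$. By compactness the same holds for finitely many of them. Farkas' lemma gives a non-negative relation among their normals for which the combination of the right-hand sides is negative. Decompose it into non-negative relations of minimal support, and keep one for which the combination is still negative.
\end{proof}

For $k>n$ we put $r^{(k)}=r^{(n)}$.

\begin{lemma}\label{lem:fit}
If $K$ is a convex body and $|v_0|,\ldots,|v_k|\le r^{(k)}(K)$, then $\{v_0,\ldots,v_k\}$ fits in $K$.
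\end{lemma}

\begin{proof}
Otherwise $\prod_j(K-v_j)$ misses the diagonal of $(\R^n)^{k+1}$. Strict separation gives vectors $a_0,\ldots,a_k$ with zero sum and
\[
\sum_j h_K(a_j)<\sum_j\ip{a_j}{v_j}\le r^{(k)}(K)\sum_j|a_j|.
\]
Since their sum is zero, the $a_j$ lie in a subspace $L$ of dimension $\min(k,n)$. But $\pi_LK$ contains a ball of $L$ of radius $r^{(k)}(K)$, which gives the opposite inequality.
\end{proof}

The main theorem of~\cite{bal} says that $\sum_i r(V_i)\ge r_{(k)}(K)$ for a covering by multi-planks of rank at most $k$. It corresponds to the first entry of the maximum below.

\begin{theorem}\label{thm:multi}
Let a convex body $K$ be covered by $N$ multi-planks, the $i$th of which has rank $k_i$ and is generated by a set $V_i$ of $m_i$ points. Then
\[
\sum_{i=1}^N\frac{r(V_i)}{\max\{r_{(k_i)}(K),\,r^{(m_i-1)}(K)\}}\ge1.
\]
\end{theorem}

\begin{proof}
We use Bang's extremal argument, as in~\cite{ambrus,bal}. Denote the summands by $t_i$ and suppose $\sum t_i<1$. The set $V_i$ fits in $t_iK$, by the definition of $r_{(k_i)}$ or by Lemma~\ref{lem:fit}. So $s+V_1+\dots+V_N\subset K$ for all $s$ in a non-empty open set.

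Let $o_i$ be the translation vector of the $i$th multi-plank. Take a generic such $s$, and choose $v_i\in V_i$ maximizing $|s+\sum v_i|^2-2\sum\ip{o_i}{v_i}$. Changing a single $v_i$ strictly decreases this expression. For the point $x=s+\sum v_i\in K$ this means
\[
|x-o_i|>|x-o_i-v_i+v'|\qquad\text{for all $i$ and all }v'\in V_i\setminus\{v_i\}.
\]
These inequalities persist near $x$, so $x$ is not covered even if the multi-planks are closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Replace each $C_i$ by the closure of $C_i\cap K$, and discard empty sets. By Theorem~\ref{thm:multi} it suffices, given $C=C_i$ and $\rho>r^{(k)}(C)$, to enclose $C$ in a multi-plank with at most $k+1$ generators and $r(V)=\rho$. This is done in~\cite{bal}; we include a short argument.

Lemma~\ref{lem:dual}, applied to a suitable $k$-dimensional projection, gives at most $k+1$ unit vectors $u_j$ whose only relation is $\sum p_ju_j=0$, where $p_j>0$, $\sum p_j=1$, and $\rho':=\sum p_jh_C(u_j)<\rho$. Because there is no other relation, we can translate $C$ so that $h_C(u_j)=\rho'$ for all $j$. Let $V=\{\rho u_j\}$. For $x\in C$ and $v\in V$,
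\[
\sum_jp_j|x-v+\rho u_j|^2=|x|^2+2\left(\rho^2-\ip xv\right)>|x|^2.
\]
Hence $x$ lies in the multi-plank generated by $V$.
\end{proof}

\section{Plank-avoiding walks}\label{sec:walk}

In Sections~\ref{sec:walk}--\ref{sec:main} we assume that $n$ exceeds a large absolute constant, and we put
\[
\ell=\lceil\log^2n\rceil.
\]
Thus $\ell$ absorbs constants, and $2^{\ell}$ absorbs fixed powers of $n$.

Bang's argument locates an uncovered point within a Euclidean ball. To work in an asymmetric body, we want a random uncovered point that is controlled in each direction separately. Steered random walks and subgaussian distributions serve a similar purpose in discrepancy theory~\cite{bansal,dgln}.

\begin{definition}
A \emph{walk} is a random sequence $x_0,\ldots,x_M$, with $x_0$ and $M$ fixed, whose steps have the form $x_{t+1}-x_t=\sum_\alpha\eps_\alpha z_\alpha$. Here the finite, possibly empty, list of vectors $z_\alpha$ is determined by the past, and the $\eps_\alpha$ are new independent fair signs. The \emph{variation} is the sum of $z_\alpha z_\alpha^\top$ over all steps and all $\alpha$. For positive definite $U$, a \emph{$U$-walk} is a walk whose variation is always $\preceq U^2$. We write $\dist_U(x,D)=\inf_{y\in D}|U^{-1}(y-x)|$.
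\end{definition}

\begin{lemma}\label{lem:azuma}
A $U$-walk satisfies $\E|\ip a{x_M-x_0}|\le|Ua|$ for all $a$. It visits a given closed convex set $D$ with probability at most $\exp(-\frac12\dist_U(x_0,D)^2)$.
\end{lemma}

\begin{proof}
The first claim follows from the orthogonality of martingale increments. For the second, assume $U=\Id$ and $x_0=0$. Let $a$ be the point of $D$ nearest to $0$, and let $A_t$ be the variation up to time $t$. Since $\cosh s\le e^{s^2/2}$, the process $\exp(\ip a{x_t}-\frac12\ip a{A_ta})$ is a supermartingale. It starts at $1$ and is at least $e^{|a|^2/2}$ whenever $x_t\in D$.
\end{proof}

Put
\[
J=\left\lceil\sqrt{\log n/\log\log n}\right\rceil,\qquad R=n^{3/J},\qquad \Gamma=2R\,\ell^{10J+10}.
\]
Then $\log\Gamma=O(\sqrt{\log n\log\log n})$.

\begin{theorem}\label{thm:walk}
Let $P_i$, $i\in\mathcal I\sqcup\mathcal I'$, be finitely many planks with unit normals $u_i$ and Euclidean widths $\omega_i>0$. For $i\in\mathcal I'$, let $D_i\subset P_i$ be a closed convex set. Suppose that a symmetric matrix $S$, a number $\sigma>0$ and a point $x_0$ satisfy
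\begin{gather}
\sum_{i\in\mathcal I}\omega_iu_iu_i^\top\preceq S,\qquad\sigma\,\Id\preceq S\preceq n^2\sigma\,\Id,\label{eq:S}\\
\sum_{i\in\mathcal I'}\omega_i\exp\left(-\tfrac12\dist_{\Gamma S}(x_0,D_i)^2\right)\le\sigma.\label{eq:far}
\end{gather}
Then there is a $\Gamma S$-walk from $x_0$ which, with probability at least $9/10$, ends outside all $P_i$, $i\in\mathcal I$, and all $D_i$, $i\in\mathcal I'$.
\end{theorem}

The walk runs in $J$ phases of decreasing amplitude. Each phase but the last ends at a point where the normals of the nearby planks do not concentrate near any subspace, in the following sense.

\begin{definition}
A family of planks is \emph{$(F,\eta,\kappa)$-spread} if, for every subspace $G$ of the subspace $F$, its members with $|\pi_Gu_i|<\eta$ have total width at most $\kappa(\dim F-\dim G)$.
\end{definition}

This property passes to subfamilies, and the constants $\kappa$ add under unions. It also survives enlarging $F$ to $F'$: given $G'\subset F'$, apply the definition to $G'\cap F$.

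\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Rescale so that $\sigma=1$. In this proof, ``plank'' means $P_i$ with $i\in\mathcal I$. For $1\le j\le J$, let $E_j$ be the spectral subspace of $S$ for the interval $[R^{j-1},R^j)$, and let $F_j=E_j\oplus\dots\oplus E_J$. Then $F_1=\R^n$. Assign to each plank a \emph{level} $j$ for which $|\pi_{E_j}u_i|^2\ge1/J$. Put
\[
s_j=\ell^{10J+10}R^j,\quad q_j=\ell^{-10j},\quad\kappa_j=q_js_j/\ell^3,\quad\eta_j=j/\ell,\quad\delta_j=\ell s_j,
\]
and $\delta_0=0$. Note that $\kappa_j\ge\ell^7R^j$, $\eta_j^2\le1/(2J)$ and $R\ge2$.

The phases are run in the order $j=J,\ldots,1$. A phase may \emph{fail}, and then the walk stops. The variation of phase $j$ will always be $\preceq s_j^2\pi_{F_j}$. The result is therefore a $\Gamma S$-walk, since
\[
\sum_js_j^2\pi_{F_j}\preceq2\sum_js_j^2\pi_{E_j}\preceq\Gamma^2S^2.
\]
At the start of phase $j$ the following will hold:
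\begin{itemize}
\item[$(*_j)$] the planks of level at least $j$ within distance $\delta_j$ of the current point are $(F_j,\eta_j,\kappa_j)$-spread.
\end{itemize}

\textbf{Step 1.} \emph{The planks of level $j$ are $(F_j,\eta_j,\kappa_j/2)$-spread.}
It suffices to prove this with $E_j$ in place of $F_j$. Let $G\subset E_j$, and let $V$ be its orthogonal complement in $E_j$. A plank of level $j$ with $|\pi_Gu_i|<\eta_j$ has $|\pi_Vu_i|^2\ge1/(2J)$. So these planks have total width at most
\[
2J\tr(\pi_VS)\le2JR^j\dim V\le\tfrac12\kappa_j\dim V.
\]
In particular $(*_J)$ holds. From now on we describe phase $j$, assuming $(*_j)$.

\textbf{Step 2.} \emph{Division into classes.}
Call the planks in $(*_j)$ \emph{near}, and let $\Omega$ be their total width. Taking $G=0$ shows that $\Omega\le\kappa_jn$. Consider the operator $\sum_{\text{near}}\omega_i(\pi_{F_j}u_i)(\pi_{F_j}u_i)^\top$ on $F_j$, and let $H$ be its spectral subspace for $[0,2\kappa_j]$. The trace is at most $\Omega$, so $H$ has codimension at most $\Omega/(2\kappa_j)$ in $F_j$.

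The near planks with $|\pi_Hu_i|\ge\eta_j$ form the first \emph{class}. By $(*_j)$, the others have total width at most $\Omega/2$, and there are none if $\Omega<2\kappa_j$. Repeat the construction with them. This divides the near planks into at most $\log_2n+1$ classes, each with its own subspace $H$. Write $y_i=\pi_Hu_i$, with $H$ the subspace of the class of $i$. Then
\begin{equation}\label{eq:near}
\sum_{\text{near}}\omega_iy_iy_i^\top\preceq2\ell\kappa_j\,\Id.
\end{equation}

The remaining planks of level at least $j$ form one more class, the \emph{far} class, with $H=F_j$ and $y_i=\pi_Hu_i$. If $j=1$, we also put the sets $D_i$ in this class. There are at most $\ell$ classes in all. We always have $\eta_j\le|y_i|\le1$, and $\ip{u_i}{y_{i'}}=\ip{y_i}{y_{i'}}$ when $i,i'$ are in the same class.

\textbf{Step 3.} \emph{The rule of motion.}
A plank is \emph{active} when the current point is within distance $\delta_{j-1}$ of it. A set $D_i$ is active when it contains the current point. In either case, while $i$ is active, $\ip{u_i}x$ lies in a fixed interval of length $b_i=\omega_i+2\delta_{j-1}$. Put
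\[
c_i=\omega_i/b_i,\qquad\mu_i=2\omega_is_j/q_j.
\]
A \emph{crowd} is a non-empty set $\mathcal A$ of active members of one class such that
\[
\sum_{i'\in\mathcal A}c_{i'}\ip{y_i}{y_{i'}}^2\ge q_j\qquad\text{for every }i\in\mathcal A.
\]
As long as there is a crowd, choose one and make the step $\tau\sum_{i\in\mathcal A}\eps_i\sqrt{c_i}\,y_i$. Here $\tau>0$ is fixed, and so small that every step is shorter than $\min_ib_i/2$, every step has variation of norm at most $s_j^2/2$, and $c_i\tau^2\le\mu_i$ for all $i$.

Let $\theta_i$ be $c_i\tau^2$ times the number of steps of this phase whose crowd contains $i$. The variation of the phase is $A=\sum_i\theta_iy_iy_i^\top$. The phase fails as soon as $\|A\|>s_j^2/2$. Otherwise it ends when there is no crowd. Every step adds at least $\tau^2\eta_j^2\min_ic_i$ to $\tr A$, so the number of steps is bounded. In all cases $A\preceq s_j^2\pi_{F_j}$.

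\textbf{Step 4.} \emph{Phase $j$ fails with probability at most $1/(10J)$.}
We claim that, conditionally on any history within the phase,
\begin{equation}\label{eq:local}
\text{the expected further increase of $\theta_i$ is at most $\mu_i$.}
\end{equation}
The argument is a discrete form of Tanaka's formula for local time. Double the interval of length $b_i$ from Step~3 about its center. Let $\psi$ be a convex $b_i$-Lipschitz function on $\R$ with $\psi''=1$ on the doubled interval. No step decreases $\psi(\ip{u_i}x)$ in expectation. A step whose crowd contains $i$ keeps $\ip{u_i}x$ in the doubled interval, so it increases $\psi(\ip{u_i}x)$ in expectation by
\[
\frac{\tau^2}2\sum_{i'\in\mathcal A}c_{i'}\ip{y_i}{y_{i'}}^2\ge\frac{\tau^2q_j}2.
\]
The rest of the phase is an $s_j\Id$-walk, so the total expected increase is at most $b_is_j$ by Lemma~\ref{lem:azuma}. The expected number of further steps involving $i$ is thus at most $2b_is_j/(\tau^2q_j)$, which proves~\eqref{eq:local}.

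The increments of $\theta_i$ are at most $\mu_i$. Hence~\eqref{eq:local} and Markov's inequality give $\Prob(\theta_i\ge3p\mu_i)\le2^{-p}$, by induction on $p$. Applying~\eqref{eq:local} once more, at the first time that $\theta_i\ge3\ell\mu_i$, we get
\[
\E(\theta_i-4\ell\mu_i)_+\le2^{-\ell}\mu_i.
\]
For a member of the far class, we apply~\eqref{eq:local} at the first time it is active. The region where a far plank is active is convex, and lies at distance at least $\delta_j-\delta_{j-1}\ge\ell s_j/2$ from the starting point of the phase. So Lemma~\ref{lem:azuma} gives $\E\theta_i\le e^{-\ell^2/8}\mu_i\le2^{-\ell}\mu_i$. These bounds for planks hold conditionally on the previous phases. For a set $D_i$, Lemma~\ref{lem:azuma} applied to the whole walk gives the unconditional bound
\[
\E\theta_i\le\mu_i\exp\left(-\tfrac12\dist_{\Gamma S}(x_0,D_i)^2\right).
\]

Let $\Theta=\sum_{\text{near}}(\theta_i-4\ell\mu_i)_++\sum_{\text{far}}\theta_i$, with $\Theta=0$ if the phase is never reached. We have $\sum_{i\in\mathcal I}\omega_i\le\tr S\le n^3\le2^\ell$. Together with~\eqref{eq:far}, this gives $\E\Theta\le4s_j/q_j$. By~\eqref{eq:near},
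\[
\|A\|\le4\ell\cdot\frac{2s_j}{q_j}\cdot2\ell\kappa_j+\Theta=\frac{16s_j^2}\ell+\Theta.
\]
So failure requires $\Theta>s_j^2/4$, which has probability at most $16/(q_js_j)\le1/(10J)$.

\textbf{Step 5.} \emph{The end of a successful phase.}
No singleton is a crowd, so every active member of a class has $c_i<q_j|y_i|^{-4}\le q_j\ell^4<1/2$. If $j=1$, then all $c_i$ equal $1$. Thus nothing is active, and the walk has ended outside all the planks and all the $D_i$.

Let $j\ge2$. We must prove $(*_{j-1})$. For an active plank, $c_i<1/2$ gives $\omega_i\le4\delta_{j-1}c_i$. Let $G\subset F_j$ have codimension $d$ in $F_j$. Fix a class, with subspace $H$, and let $\mathcal A$ consist of its active members with $|\pi_Gu_i|<\eta_{j-1}$. Let $V$ be the orthogonal complement of $G\cap H$ in $H$. Then $\dim V\le d$, and for $i\in\mathcal A$,
\[
|\pi_Vy_i|^2=|\pi_Hu_i|^2-|\pi_{G\cap H}u_i|^2\ge\eta_j^2-\eta_{j-1}^2\ge\ell^{-2}.
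\]
Put $X=\sum_{i\in\mathcal A}c_iy_iy_i^\top$ and $c=\sum_{i\in\mathcal A}c_i$. No subset of $\mathcal A$ is a crowd. We can therefore delete its members one at a time so that deleting $i$ decreases $\sum_{i,i'}c_ic_{i'}\ip{y_i}{y_{i'}}^2$ by at most $2q_jc_i$. It follows that $\|X\|_\HS^2\le2q_jc$, and
\[
\ell^{-2}c\le\tr(\pi_VX)\le\sqrt{2dq_jc},\qquad\text{so}\qquad c\le2\ell^4q_jd.
\]
Summing over the classes, the active planks of level at least $j$ with $|\pi_Gu_i|<\eta_{j-1}$ have total width at most
\[
\ell\cdot4\delta_{j-1}\cdot2\ell^4q_jd=8\kappa_{j-1}d/\ell\le\kappa_{j-1}d/2.
\]
So the active planks of level at least $j$ are $(F_j,\eta_{j-1},\kappa_{j-1}/2)$-spread. Enlarge $F_j$ to $F_{j-1}$, and add the planks of level $j-1$ using Step~1. This gives $(*_{j-1})$.

By Step~4, all $J$ phases succeed with probability at least $9/10$.
\end{proof}

\section{Narrow and wide sets}\label{sec:wide}

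A set of small inradius need not lie in a comparably thin plank, as the regular simplex shows. The next lemma says that a set which lies in no such plank is easy to avoid. Such sets will play the role of the $D_i$.

Let $g$ be a standard Gaussian vector in $\R^n$. We use three standard facts.
\begin{itemize}
\item If $f$ is $1$-Lipschitz, then $f(g)$ has variance at most $1$, and $\Prob(f(g)\le\E f(g)-t)\le e^{-t^2/2}$ for $t\ge0$.
\item For unit vectors $e_1,\ldots,e_m$, we have $\E\max_j|\ip g{e_j}|\le\sqrt{2\log(2m)}$.
\item Every finite-dimensional normed space has an \emph{Auerbach basis}: a basis of unit vectors in which no coordinate of a vector exceeds its norm in absolute value.
\end{itemize}

\begin{lemma}\label{lem:wide}
Let $K$ be a convex body with the origin in its interior, let $C$ be non-empty, compact and convex, and let $r>r_K(C)$. Then $C$ lies in a plank of relative width $2(n+1)r$. Moreover, one of the following holds.
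\begin{enumerate}
\item $C$ is \emph{narrow}: it lies in a plank of relative width $2\ell^6r$.
\item $C$ is \emph{wide}: there is a random vector $\zeta\in\ell^6rK$, independent of $g$, such that for all $y\in\R^n$ and all positive definite $U$,
\[
\E\exp\left(-\tfrac12\dist_U(y+\zeta+Ug,C)^2\right)\le2^{2-\ell}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Rescaling the vectors of Lemma~\ref{lem:dual}, we obtain at most $n+1$ vectors $a_j$ and weights $p_j>0$ with
\[
\sum p_j=1,\qquad\sum p_ja_j=0,\qquad h_K(a_j)=1,\qquad\sum p_jh_C(a_j)<r.
\]
Choose $x_j\in K$ with $\ip{a_j}{x_j}=1$. The functions $f_j(x)=h_C(a_j)-\ip{a_j}x$ are non-negative on $C$, and $\sum p_jf_j<r$. So $C$ has diameter at most $2r$ in the seminorm
\[
\nu(x)=\sum_jp_j|\ip{a_j}x|.
\]
Given $x\in K$, the functional $\sum_jp_j\sign(\ip{a_j}x)\,a_j$ varies by at least $\nu(x)$ on $K$ and by at most $2r$ on $C$. So if $\nu(x)>0$, then $C$ lies in a plank of relative width $2r/\nu(x)$. For some $j$ we have $\nu(x_j)\ge p_j\ge1/(n+1)$, which proves the first claim. Assume now that $C$ is not narrow. Then $\nu\le\ell^{-6}$ on $K$.

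\textbf{Step 1.} \emph{The random shift.}
Draw $j_1,\ldots,j_\ell$ independently from the distribution $(p_j)$. The sum $\sum_{t\ne t'}|\ip{a_{j_t}}{x_{j_{t'}}}|$ has expectation at most $\ell^{-4}$. Condition on the event that it is at most $1/2$, which has probability at least $1/2$. Put $\zeta=\ell^5r\sum_tx_{j_t}\in\ell^6rK$. Then
\begin{equation}\label{eq:zeta}
\nu(\zeta)\le r,\qquad\ip{a_{j_t}}\zeta\ge\ell^5r/2\quad\text{for all }t.
\end{equation}

This construction is unaffected by linear changes of coordinates and by translations of $C$, so we may assume $U=\Id$ and $y=0$. Call a value of $\zeta$ \emph{bad} if $\E_g\dist(\zeta+g,C)\le\ell$. For any other value, Gaussian concentration gives
\[
\E_g\exp\left(-\tfrac12\dist(\zeta+g,C)^2\right)\le2e^{-\ell^2/8}\le2^{1-\ell}.
\]
It remains to show that $\zeta$ is bad with probability at most $2^{1-\ell}$. Write $\widehat x$ for the point of $C$ nearest to $x$. By Jensen's inequality, $|\zeta-\widehat\zeta|\le\ell$ for bad $\zeta$. We may assume that a bad value exists; fix one and call it $\zeta_0$.

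\textbf{Step 2.} \emph{The $a_j$ are close to a subspace of small dimension.}
Write $g=g'+g''$, where $g'=\widehat{\zeta_0+g}-\widehat{\zeta_0}$. Then $\nu(g')\le2r$ and $|g''|\le\dist(\zeta_0+g,C)+\ell$, so $\E|g''|^2\le4\ell^2+1\le5\ell^2$. Consider $Y=\E\,g(g'')^\top$. (Taking the linear part of a function of $g$ is a device from the theory of $K$-convexity~\cite{pisier}.) Bessel's inequality gives $\|Y\|_\HS^2\le5\ell^2$. Also $\Id-Y=\E\,g(g')^\top$, so for suitable unit vectors $e_j$,
\[
\sum_jp_j|(\Id-Y)a_j|=\E\sum_jp_j\ip g{e_j}\ip{g'}{a_j}\le2r\,\E\max_j|\ip g{e_j}|\le\ell r/2.
\]
By the singular value decomposition, $Y=Y_1+Y_2$, where $Y_1$ has rank at most $20\ell^2$ and $\|Y_2\|\le1/2$. Let $V$ be the range of $(\Id-Y_2)^{-1}Y_1$. For every $a$, the vector $a-(\Id-Y_2)^{-1}(\Id-Y)a$ lies in $V$. Therefore
\[
\dim V\le20\ell^2,\qquad\sum_jp_j\dist(a_j,V)\le\ell r.
\]

\textbf{Step 3.} \emph{A common bound for all bad values.}
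Take an Auerbach basis $(w_s)$ of $(V,\nu)$ modulo the null space of $\nu$, and put $\beta_j=\sum_s|\ip{a_j}{w_s}|$. Then $\sum p_j\beta_j\le20\ell^2$, and $|\ip{a_j}w|\le\beta_j\nu(w)$ for $w\in V$.

Let $\zeta$ be bad, and let $z=(\zeta-\widehat\zeta)-(\zeta_0-\widehat{\zeta_0})$. Then $|z|\le2\ell$ and $\nu(z)\le4r$. Hence $|\ip{a_j}{z-\pi_Vz}|\le2\ell\dist(a_j,V)$, and $\nu(\pi_Vz)\le4r+2\ell^2r\le3\ell^2r$. Since $\zeta=(\widehat\zeta-\widehat{\zeta_0})+\zeta_0+z$, for every $j$ we have
\[
\ip{a_j}\zeta\le\phi_j:=f_j(\widehat{\zeta_0})+|\ip{a_j}{\zeta_0}|+2\ell\dist(a_j,V)+3\ell^2r\beta_j.
\]
The numbers $\phi_j\ge0$ do not depend on $\zeta$, and
\[
\sum_jp_j\phi_j\le(2+2\ell^2+60\ell^4)r\le\ell^5r/4.
\]
So the indices with $\phi_j\ge\ell^5r/2$ have total weight at most $1/2$. By~\eqref{eq:zeta}, if $\zeta$ is bad then all of $j_1,\ldots,j_\ell$ are among them. This has probability at most $2^{-\ell}$ before the conditioning, and at most $2^{1-\ell}$ after it.
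\end{proof}

\section{Relative inradius theorem}\label{sec:main}

It remains to choose a Euclidean structure in which the walk can be kept inside $K$. The choice below is a regularized form of Ball's symmetrization~\cite{ball}; see~\cite{ap} for another variational form. The regularization keeps the condition number polynomial in $n$.

\begin{lemma}\label{lem:position}
Let finitely many planks $P_i$, $i\in\mathcal I$, have total relative width at most $W>0$ with respect to a convex body $K$. After a linear change of coordinates, $K$ has diameter at most $n^2$, and there are a symmetric matrix $S$ and a set $Z$ such that:
\begin{enumerate}
\item condition~\eqref{eq:S} holds with $\sigma=W/n$;
\item $Z$ fits in $7\ell WK$;
\item $\Prob(\xi\in Z)\ge9/10$ for every random vector $\xi$ that satisfies
\[
\Prob\left(|\ip a\xi|\ge t|Sa|\right)\le2e^{-t^2/2}\qquad\text{for all }a\ne0,\ t\ge0.
\]
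\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{The coordinates.}
Let $\lambda_iW$ be the relative width of $P_i$. Scale its normal $a_i$ so that $h_{K-K}(a_i)=1$, and choose $v_i\in K-K$ with $\ip{a_i}{v_i}=1$. To the vectors $v_i$ with weights $\lambda_i$, add an Auerbach basis $e_1,\ldots,e_n$ of the norm with unit ball $K-K$, with weights $1/n$. Denote the whole family by $(v_\alpha,\lambda_\alpha)$. Then $\sum\lambda_\alpha\le2$, and $T=\sum\lambda_\alpha v_\alpha v_\alpha^\top$ is positive definite.

Start in coordinates where $T=\Id$. For positive definite $Q$, let
\[
\Phi(Q)=\sum_{i\in\mathcal I}\frac{\lambda_i}{\ip{a_i}{Q^{-1}a_i}}+\log\det Q-2\tr Q.
\]
By Cauchy--Schwarz, $1/\ip{a_i}{Q^{-1}a_i}\le\ip{v_i}{Qv_i}$, so the sum here is at most $\tr Q$. Thus $\Phi(Q)\le\log\det Q-\tr Q$, and $\Phi$ attains its maximum. At a maximum point,
\[
\sum_{i\in\mathcal I}\lambda_i\frac{(Q^{-1}a_i)(Q^{-1}a_i)^\top}{\ip{a_i}{Q^{-1}a_i}^2}+Q^{-1}=2\,\Id.
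\]
Hence $Q\succeq\frac12\Id$. Multiplying by $Q$ and taking traces gives $2\tr Q\le\tr Q+n$, so $Q\preceq n\,\Id$.

Now apply the map $Q^{1/2}$ to the space. Then $T$ becomes $Q$, and $a_i$ becomes $Q^{-1/2}a_i$. In the new coordinates, with $u_i=a_i/|a_i|$,
\begin{equation}\label{eq:T}
\tfrac12\Id\preceq T\preceq n\,\Id,\qquad\sum_{i\in\mathcal I}\frac{\lambda_i}{|a_i|^2}u_iu_i^\top\preceq2T.
\end{equation}
In particular $|e_s|\le n$ for all $s$. Since $K-K\subset\sum_s[-e_s,e_s]$, the diameter of $K$ is at most $n^2$.

\textbf{Step 2.} \emph{The matrix $S$.}
The Euclidean width of $P_i$ is $\omega_i=W\lambda_i/|a_i|$. So $\sum\omega_iu_iu_i^\top=WM_1M_2^\top$, where $M_1$ has columns $\sqrt{\lambda_i}\,u_i/|a_i|$ and $M_2$ has columns $\sqrt{\lambda_i}\,u_i$. We have $\|M_2\|_\HS\le1$, and $\|T^{-1/2}M_1\|\le\sqrt2$ by~\eqref{eq:T}. Put $S=\sum\omega_iu_iu_i^\top+\frac Wn\Id$. Then
\[
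\|T^{-1/2}S\|_\HS\le\sqrt2\,W+\frac Wn\sqrt{2n}\le2W.
\]
Consequently $\|S\|\le2\sqrt n\,W\le nW$, which proves (1).

\textbf{Step 3.} \emph{The set $Z$.}
Let $\rho_\alpha=|ST^{-1}v_\alpha|$. Then $\sum\lambda_\alpha\rho_\alpha^2=\tr(ST^{-1}S)\le4W^2$, so $\sum\lambda_\alpha\rho_\alpha\le3W$. Define
\[
Z=\ell\sum_\alpha\lambda_\alpha\rho_\alpha[-v_\alpha,v_\alpha]+\frac W{2n}\sum_{s=1}^n[-e_s,e_s].
\]
For $v\in K-K$, the segment $[-v,v]$ fits in $2K$. This gives (2).

For (3), write $\xi=\sum\lambda_\alpha\xi_\alpha v_\alpha$, where $\xi_\alpha=\ip{T^{-1}v_\alpha}\xi$. Truncating each $\xi_\alpha$ at $\pm\ell\rho_\alpha$ gives a point of the first summand of $Z$. The remainder has expected $(K-K)$-norm at most
\[
\sum_\alpha\lambda_\alpha\E(|\xi_\alpha|-\ell\rho_\alpha)_+\le3W\int_\ell^\infty2e^{-t^2/2}\,dt\le\frac W{20n}.
\]
With probability at least $9/10$ it lies in $\frac W{2n}(K-K)$, and hence in the second summand.
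\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Taking the product of $K$ and of every $C_i$ with the same cube does not change the relative inradii. So, at the cost of increasing $c_0$, we may assume that $n$ is large. As before, we may assume that the $C_i$ are compact and non-empty. Place the origin in the interior of $K$.

Take any numbers $r_i>r_K(C_i)$, and put $W=2\ell^6\sum r_i$. We show that $15\ell\Gamma W>1$. This gives $\sum r_K(C_i)\ge1/(30\ell^7\Gamma)$, which is the required bound. Suppose instead that $15\ell\Gamma W\le1$.

Let $\mathcal I$ index the narrow sets, and enclose each of them in a plank $P_i$ of relative width $2\ell^6r_i$. Apply Lemma~\ref{lem:position} to these planks, and use its coordinates from now on. Let $\mathcal I'$ index the remaining sets, and put $D_i=C_i$ for them. By Lemma~\ref{lem:wide}, each $D_i$ lies in a plank of Euclidean width $\omega_i=2(n+1)n^2r_i$, and $\sum_{i\in\mathcal I'}\omega_i\le n^3W$. The same lemma provides random vectors $\zeta_i$, $i\in\mathcal I'$, which we take to be independent. Their sum lies in $WK$.

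Since $W+14\ell\Gamma W\le1$, there is a point $y$ with
\[
y+WK+\Gamma Z+\Gamma Z\subset K.
\]
Put $x_0=y+\sum_{i\in\mathcal I'}\zeta_i+\Gamma Sg$. Apply Lemma~\ref{lem:wide} to each $D_i$, conditionally on the shifts other than $\zeta_i$. It shows that the left-hand side of~\eqref{eq:far} has expectation at most $2^{2-\ell}n^3W\le\sigma/10$. So~\eqref{eq:far} holds with probability at least $9/10$. Also $Sg\in Z$ with probability at least $9/10$. Fix an outcome with both properties.

Run the walk of Theorem~\ref{thm:walk} from $x_0$, and let $x$ be its endpoint. By Lemma~\ref{lem:azuma} applied to halfspaces, $\xi=(x-x_0)/\Gamma$ satisfies the hypothesis of Lemma~\ref{lem:position}(3). So with probability at least $8/10$, we have $\xi\in Z$ and $x$ lies in none of the $C_i$. But $\xi\in Z$ implies $x\in y+WK+\Gamma Z+\Gamma Z\subset K$, a contradiction.
\end{proof}

\section{Intrinsic inradii in normed spaces}\label{sec:normed}

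Balitskiy~\cite{bal} conjectured that $\sum_ir_B^{(k)}(C_i)\ge r^B_{(k)}(K)$ for every $B$, every $k$, and every covering of $K$ by convex sets. Taken literally, this fails already for $N=1$, because the lower intrinsic inradius can exceed the upper one.

\begin{example}
Let $B$ be the unit disk centered at $(0,1/2)$, and let $K=C_1=[-1,1]\times[-2,2]$. Then $r_B^{(1)}(K)=1$. The horizontal diameter of $B$ misses the origin. So, for some $\eps>0$, every chord of $B$ through the origin has horizontal extent at most $2-\eps$. Its vertical extent is at most $2$. Hence $r^B_{(1)}(K)>1$.
\end{example}

Theorem~\ref{thm:euclid} suggests $r_B^{(k)}(K)$ as the correct right-hand side. Both versions hold up to a subpolynomial factor.

\begin{theorem}
Let $n\ge3$, and let a convex body $K\subset\R^n$ be covered by convex sets $C_1,\ldots,C_N$. Then for every $B$ and every $1\le k\le n$,
\[
\sum_{i=1}^Nr_B^{(k)}(C_i)\ge\gamma_n\,r_B^{(k)}(K)\ge\gamma_n\,\frac k{k+1}\,r^B_{(k)}(K).
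\]
\end{theorem}

\begin{proof}
The functional $r_B^{(k)}$ is monotone, homogeneous and translation invariant. So $r_B^{(k)}(C_i)\ge r_K(C_i)\,r_B^{(k)}(K)$, and Theorem~\ref{thm:main} gives the first inequality.

For the second, let $r>r_B^{(k)}(K)$. Lemma~\ref{lem:dual}, applied to a suitable $k$-dimensional projection, gives $m\le k+1$ vectors $a_j$ with zero sum and $\sum h_K(a_j)<r\sum h_B(a_j)$. Choose a $k$-dimensional subspace $L$ containing points of $B$ at which the $\min(m,k)$ largest of the values $h_B(a_j)$ are attained. Since $h_{B\cap L}\ge0$,
\[
\sum_jh_K(a_j)\ge r^B_{(k)}(K)\sum_jh_{B\cap L}(a_j)\ge\frac k{k+1}\,r^B_{(k)}(K)\sum_jh_B(a_j).
\]
Thus $r>\frac k{k+1}r^B_{(k)}(K)$.
\end{proof}

Outside Theorem~\ref{thm:walk}, the proof of Theorem~\ref{thm:main} loses only a fixed power of $\log n$. A polylogarithmic $\Gamma$ in that theorem would therefore give a polylogarithmic loss throughout. The exact statement remains open. By the first paragraph of the last proof, it is equivalent to its case $B=K$, $k=n$, which is the conjecture of Ambrus~\cite{ambrus}.

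\begin{conjecture}
For every $B$ and $k$, if a convex body $K$ is covered by convex sets $C_1,\ldots,C_N$, then $\sum_ir_B^{(k)}(C_i)\ge r_B^{(k)}(K)$.
\end{conjecture}

\end{document}
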